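# Rational curves through every point of an elliptic K3 surface over $\overline{\mathbb F}_p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bogomolov proposed in 1981 that every algebraic point of a K3 surface over a finite field lies on a rational curve. Bogomolov and Tschinkel proved this for Kummer surfaces. We prove it for all elliptic K3 surfaces in characteristic $p\ge5$. It follows for all K3 surfaces of Picard number at least 5, and for all Enriques surfaces, in these characteristics.

## 1. Introduction

Throughout, $p\ge 5$ and $k=\overline{\mathbb F}_p$. A *rational curve* is an irreducible curve of geometric genus 0. An *elliptic fibration* is a morphism to $\mathbb P^1$ whose generic fibre is a smooth curve of genus one. No section is required.

Bogomolov's proposal is recorded in [BT05] and stated as Conjecture 1.1 in [BM]. Over finite fields it reads as follows.

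**Conjecture.** Every $k$-point of a K3 surface over $k$ lies on a rational curve.

**Previous results.** Bogomolov and Tschinkel [BT05] proved the conjecture for Kummer surfaces, for generalized Kummer surfaces when $p\ge7$, and for K3 surfaces dominated by these. It is clear for unirational K3 surfaces, and a recent preprint of Zou [Zo] proves unirationality for supersingular K3 surfaces of Artin invariant at most 9. All these surfaces have Picard number at least 17, and I know of no earlier case of smaller Picard number. Tayou [Ta] proved that every elliptic K3 surface over $k$ contains infinitely many rational curves, with no control on the points they contain.

**New results.**

**Theorem 1.** *Let $\pi\colon X\to\mathbb P^1$ be an elliptic fibration on a K3 surface over $k$. Every finite set of $k$-points on smooth fibres of $\pi$ is contained in a single rational curve. This curve can be chosen to be defined over a finite field that depends only on $(X,\pi)$.*

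**Corollary 2.** *Let $X/k$ be an elliptic K3 surface, a K3 surface of Picard number $\rho\ge5$, or an Enriques surface. Every $k$-point of $X$ lies on a rational curve, and any two $k$-points are joined by a chain of rational curves.*

*Proof.* In the elliptic case, singular fibres are connected unions of rational curves, and a rational curve through a point of a smooth fibre meets every fibre. A K3 surface with $\rho\geq5$ is elliptic [Hu, Ch. 11, §1]. The K3 cover of an Enriques surface has $\rho\ge10$. ∎

We do not treat non-elliptic K3 surfaces, characteristics 2 and 3, or the version of the conjecture over number fields.

**Method.** We start from the mechanism of van Luijk's paper on Heron triangles [vL], used also in [BT00]. After base change a rational multisection becomes a section, and its multiples give further rational curves. Over $k$ these multiples meet each fibre in a finite set, because every point is torsion. We therefore use two fibrations. Reaching a prescribed point then becomes a primitive point problem of Lang–Trotter type. We solve it by sieving with many independent multisections at once, adapting the method of Gupta and Murty [GM] (see [HV] for function fields).

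The second fibration is found on a Tate–Shafarevich twist. Such twists are used in [BT00] and [Ta], and Gong [Go] uses them to obtain second fibrations in characteristic zero.

We use the following standard facts [Hu, Ch. 2 and 11].

- An elliptic fibration on a K3 surface has no multiple fibres, and the Euler numbers of its fibres add up to 24.
- Its Jacobian fibration is a K3 surface with the same fibre types and Picard number.
- Every primitive isotropic class in $\mathrm{NS}(X)$ is carried to the fibre class of an elliptic fibration by a sign and reflections in $(-2)$-classes.

For a set $S$ of primes, "prime to $S$" means divisible by no prime in $S$.

## 2. Self-maps

Let $\pi\colon X\to B=\mathbb P^1$ be an elliptic fibration on a K3 surface. Put $K=k(B)$. Let $X_\eta$ be the generic fibre, $J$ its Jacobian, and $X^\pi$ the union of the smooth fibres. A *multisection* is an irreducible curve dominating $B$. Every rational curve meeting $X^\pi$ is a multisection.

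Fix a divisor $H$ of fibre degree $d\ge2$. For $x\in X^\pi$, let $\delta(x)$ be the class of $dx-H$ in the Jacobian of the fibre of $x$. For $x,y$ in the same fibre we have $\delta(x)-\delta(y)=d(x-y)$. For $a\in\operatorname{End}_K(J)$ define a $B$-morphism
$$\mu_a\colon X^\pi\to X^\pi,\qquad \mu_a(x)=x+a\,\delta(x).$$
It satisfies $\delta\mu_a=(1+da)\delta$, and it takes rational multisections to rational multisections.

Say that $\pi$ has property **(P)** if every finite subset of $X^\pi(k)$ lies on a rational curve.

**Lemma 3.**

(a) *Given $x_1,\dots,x_m\in X^\pi(k)$, there is a finite set $S$ of primes with the following property. If each $y_j$ lies in the fibre of $x_j$ and $y_j-x_j$ has order prime to $S$, then some $a\in\mathbb Z$ satisfies $\mu_a(y_j)=x_j$ for all $j$.*

(b) *If one elliptic fibration on $X$ has (P), then all do.*

*Proof.* (a) Let $S$ consist of the primes dividing $d$ or the order of some $\delta(x_j)$. We have
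$$\mu_a(y_j)=x_j+a\delta(x_j)+(1+da)(y_j-x_j).$$
By the Chinese remainder theorem, some $a$ kills the last two terms for all $j$.

(b) Suppose $\pi'$ has (P). A smooth fibre of $\pi$ has only finitely many points outside $X^{\pi'}$, so in (a) we can choose all $y_j\in X^{\pi'}$. Apply $\mu_a$ to a rational curve through the $y_j$. ∎

## 3. Primitive points

In this section $C$ is a smooth connected curve over $k$, not necessarily complete. We fix an elliptic curve $E/k$, a nonconstant morphism $g\colon C\to E$, and a finite set $S$ of primes.

**Proposition 4.** *Let $\mathcal J\to C$ be a non-isotrivial elliptic curve. Let $U_1,\dots,U_r$ and $V_1,\dots,V_r$ be two families in $\mathcal J(C)$, each linearly independent over $\mathbb Z$. There is $c\in C(k)$ such that $g(c)$ has order prime to $S$ and*
$$U_i(c)\in\mathbb Z\,V_i(c)\quad\text{for all but at most 40 indices } i.$$

*Proof.* Shrink $C$ so that all fibres are ordinary, and fix a finite field $\mathbb F$ of definition for the data. We use two theorems.

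- (Igusa; see [BLV].) The geometric monodromy of $\mathcal J$ has open image in $\prod_{\ell\ne p}\mathrm{SL}_2(\mathbb Z_\ell)$. On the étale $p$-adic Tate module it has open image in $\mathbb Z_p^\times$.
- (Ghioca [Gh].) If $K_0$ is the perfect closure of $\mathbb F(C)$, then $\mathcal J(K_0)$ is finitely generated.

The group $\mathcal J(C)$ is also finitely generated, by Lang–Néron. Choose $z_0\ge\max(S\cup\{p\})$ so that the geometric monodromy contains $\prod_{\ell>z_0}\mathrm{SL}_2(\mathbb Z_\ell)$, and so that $V_i\notin\ell\mathcal J(C)$ for all $i$ and all primes $\ell>z_0$. Enlarge $S$ to the set of all primes $\le z_0$.

**Step 1: Kummer theory at $S$** (compare [Pi]). Put $\mathcal A=E\times\mathcal J^r$ over $C$ and $s=(g,U_1,\dots,U_r)$. Multiplication by $n$ on $\mathcal A$ is a purely inseparable isogeny followed by an étale one. So the geometric solutions of $ny=s$ form a finite étale cover $Y_n$ of $C$, even when $p\mid n$.

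Let $Y$ be the inverse limit of the geometric generic fibres of the $Y_n$, for $n$ composed of primes in $S$. It is a torsor under $T=\prod_{\ell\in S}T_\ell\mathcal A$, where $T_p$ is the étale Tate module. Let $G$ be the image of $\Gamma=\operatorname{Gal}(\overline{K_0}/K_0)$ in the affine group of $Y$. We claim that $G\cap T$ is open in $T$.

Each $\ell$-component $G_\ell$ has an open pro-$\ell$ subgroup, so $G$ is open in $\prod G_\ell$. It therefore suffices to treat one $\ell$. Let $\Lambda$ be the group of linear parts of $G_\ell$. Let
$$W\subset V_\ell\mathcal A=V_\ell E\oplus(V_\ell\mathcal J)^r$$
be the $\mathbb Q_\ell$-span of the translations in $G_\ell$.

The group $\Lambda$ has a central element without eigenvalue 1. For $\ell=p$ it is abelian, and any Frobenius element will do. For $\ell\ne p$, let $\varphi$ be the Frobenius at a point with residue field of size $q_0$. For a suitable $N\geq1$, the operator $q_0^{-N}\varphi^{2N}$ on $T_\ell\mathcal J$ lies in the geometric monodromy. Hence some element of $\Lambda$ acts as $\varphi^{2N}$ on $T_\ell E$ and as the scalar $q_0^N$ on $T_\ell\mathcal J$, as required.

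The Kummer cocycle of $s$, taken modulo $W$, factors through $\Lambda$. By Sah's lemma it is a coboundary. The geometric monodromy acts trivially on $V_\ell E$, and nontrivially and absolutely irreducibly on $V_\ell\mathcal J$. Thus
$$W=W_1\oplus(V_\ell\mathcal J\otimes W_2),\qquad W_1\subset V_\ell E,\quad W_2\subset\mathbb Q_\ell^r.$$
On the geometric fundamental group, the cocycle of $g$ is the homomorphism $\pi_1(C)\to T_\ell E$ induced by $g$. It has open image and vanishes modulo $W_1$, so $W_1=V_\ell E$.

If $W_2\neq\mathbb Q_\ell^r$, a nontrivial $\mathbb Q_\ell$-combination of the $U_i$ lies in the kernel of $\mathcal J(K_0)\otimes\mathbb Q_\ell\to H^1(\Gamma,V_\ell\mathcal J)$. But this map is injective, because $K_0$ is perfect and $\mathcal J(K_0)$ is finitely generated. This proves the claim.

Fix $y\in Y$ and a Frobenius element $\varphi\in G$. Some power $\varphi^N$ fixes the class of $y$ in the finite set $Y/(G\cap T)$. Composing it with a translation gives $h\in G$ that fixes $y$ and has the same linear part as $\varphi^N$. This linear part fixes only finitely many $S$-primary torsion points. Choose an integer $n$ that kills them and whose set of prime divisors is $S$.

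Suppose $c\in C(\mathbb F_q)$ has Frobenius conjugate to $h$ on $Y_{n^2}$. Then $n$ kills $\mathcal A_c(\mathbb F_q)[n^2]$, and hence the whole $S$-primary part of $\mathcal A_c(\mathbb F_q)$. Also $s(c)\in n^2\mathcal A_c(\mathbb F_q)$. Therefore $s(c)$ has order prime to $S$.

From now on, $\mathbb F_q$ runs through those extensions of $\mathbb F$ whose Frobenius coset in the monodromy group of $Y_{n^2}$ contains $h$. Their degrees form an arithmetic progression. We let $q\to\infty$.

**Step 2: small primes.** Fix an integer $z>z_0$. The order of the geometric monodromy group of $Y_{n^2}$ has only prime factors $\le z_0$. The group $\prod_{z_0<\ell\le z}\mathrm{SL}_2(\mathbb F_\ell)$ is generated by elements of prime order $>z_0$. By Goursat's lemma, the joint geometric monodromy group is the product of these two groups.

Among the $\ell^3-\ell$ matrices in $\mathrm{GL}_2(\mathbb F_\ell)$ of determinant $q$, at most $\ell^2+\ell$ have eigenvalue 1. This is a proportion of at most $1/(\ell-1)$. By the theorems of Chebotarev and Mertens, at least
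$$(\theta/\log z+o(1))\,q\tag{1}$$
points $c\in C(\mathbb F_q)$ satisfy the following condition, where $\theta>0$ is independent of $z$.

(A) The order of $s(c)$ is prime to $S$, and no prime in $(z_0,z]$ divides $\#\mathcal J_c(\mathbb F_q)$.

**Step 3: medium primes.** Say that $i$ *fails at* $\ell$ if $V_i(c)$ does not generate $\mathcal J_c(\mathbb F_q)/\ell$.

Let $\ell>z_0$, and consider the affine plane $\ell^{-1}V_i$ over $\mathbb F_\ell$. Its geometric monodromy group is $\mathbb F_\ell^2\rtimes\mathrm{SL}_2(\mathbb F_\ell)$. Otherwise, by irreducibility, the group would contain no nontrivial translation. The element with linear part $-1$ would then be central, and its unique fixed point would give $V_i\in\ell\mathcal J(C)$.

Consequently the nonconstant affine functions $\ell^{-1}V_i\to\mathbb F_\ell$ form a geometrically connected étale cover of $C$ of degree $\ell^3-\ell$. This cover is tame. Indeed, since $p\ge5$, wild inertia acts trivially on $\mathcal J[\ell]$, and nontrivial translations have order $\ell\neq p$. So its genus is $O(\ell^3)$, and it has at most $q+O(\ell^3\sqrt q)$ points over $\mathbb F_q$.

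Let $\varphi$ be the Frobenius at $c$ and let $y_0\in\ell^{-1}V_i(c)$. Under the isomorphism $\mathcal J_c(\mathbb F_q)/\ell\cong\mathcal J_c[\ell]/(\varphi-1)$, the point $V_i(c)$ corresponds to $\varphi y_0-y_0$. If $i$ fails at $\ell$, a nonzero $\varphi$-invariant linear form $\chi$ kills $\varphi y_0-y_0$. Then $\varphi$ fixes the $\ell(\ell-1)$ functions $y\mapsto a\chi(y-y_0)+b$ with $a\neq0$.

So the number of $c$ for which some $i$ fails at some $\ell\in(z,q^{1/5}]$ is at most
$$r\sum_{z<\ell\le q^{1/5}}\Big(\frac q{\ell(\ell-1)}+O(\ell\sqrt q)\Big)\le\frac{rq}z+O(q^{9/10}).\tag{2}$$

**Step 4: large primes.** Let $\ell>q^{1/5}$. If $\mathcal J_c(\mathbb F_q)/\ell$ is not cyclic, then $\mathcal J_c[\ell]$ is rational over $\mathbb F_q$ and $\ell\mid q-1$. At most four such primes divide $q-1$. For each of them, $c$ splits completely in the cover of bases of $\mathcal J[\ell]$ with a given Weil pairing. This cover is tame and geometrically connected, of degree $\ell^3-\ell$. Hence there are $O(q/\ell^3+\sqrt q)=O(\sqrt q)$ such $c$, and we discard them.

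Suppose next that nine indices fail at the same $\ell>q^{1/5}$. The nine points $V_i(c)$ then lie in the subgroup $\ell\mathcal J_c(\mathbb F_q)$, of order at most $4q^{4/5}$. By the pigeonhole principle they satisfy a nontrivial relation $\sum n_iV_i(c)=0$ with $|n_i|\le t:=(4q^{4/5})^{1/9}$.

The section $\sum n_iV_i$ is nonzero and has height $O(t^2)$, so it vanishes at $O(t^2)$ points. There are $O(t^9)$ possible relations. This accounts for $O(t^{11})=O(q^{44/45})$ points $c$, which we also discard.

**Conclusion.** Choose $z$ with $\theta/\log z>r/z$. By (1) and (2), for large $q$ some $c$ satisfies (A), is not counted in (2), and has not been discarded. At most five primes $>q^{1/5}$ divide $\#\mathcal J_c(\mathbb F_q)$, and at most eight indices fail at each. So all but 40 indices fail at no prime outside $S$. For these, $\mathbb ZV_i(c)$ contains the whole prime-to-$S$ part of $\mathcal J_c(\mathbb F_q)$, which contains $U_i(c)$ by (A). ∎

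The constant case is easier (compare [Vo]).

**Proposition 5.** *Let $F/k$ be an elliptic curve and $\mathcal O\subset\operatorname{End}F$ an imaginary quadratic order. Let $U,V\colon C\to F$ be morphisms. Suppose that $V$ is nonconstant and that the image of $(g,U)$ lies in no translate of a proper abelian subvariety of $E\times F$. There is $c\in C(k)$ such that $g(c)$ has order prime to $S$ and $U(c)\in\mathcal O\,V(c)$.*

*Proof.* Let $A$ be the Jacobian of the completion $\overline C$. The homomorphism $\beta\colon A\to E\times F$ induced by $(g,U)$ is surjective. So there is a translate $\iota\colon\overline C\to A$ of an Abel–Jacobi map with $(g,U)=\beta\iota$. Write $V=\gamma\iota+v_0$ with $\gamma$ a homomorphism, and choose $\gamma'\colon F\to A$ with $\gamma\gamma'=[n]$, $n\ge1$. Enlarge $S$ to contain $p$ and the primes dividing $n$, the order of $v_0$, or the conductor of $\mathcal O$.

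Let $\mathbb F_q$ have large prime degree $N$ over a fixed finite field of definition of all the data. Put $G=A(\mathbb F_q)$. Its $S$-primary part $G_S$ has bounded rank, so it has no automorphism of order $N$ when $N$ is large. Thus $G_S$ is rational over the fixed field, and $|G_S|$ is bounded.

Let $M$ be the prime-to-$S$ part of $F(\mathbb F_q)$. It is a cyclic $\mathcal O$-module, since $T_\ell F$ is free of rank one over $\mathcal O\otimes\mathbb Z_\ell$ for $\ell\notin S$. The map $\gamma$ sends the prime-to-$S$ part of $G$ onto $M$. Let $\Omega$ be the set of $w\in G$ of order prime to $S$ with $\mathcal O\gamma(w)=M$. Any $c\in C(\mathbb F_q)$ with $\iota(c)\in\Omega$ has the required properties.

Let $\omega$ be the number of maximal submodules of $M$. It is at most twice the number of primes dividing $|M|$, so $2^\omega=q^{o(1)}$. We have $|\Omega|/|G|\ge2^{-\omega}/|G_S|$. By inclusion–exclusion, the indicator function of $\Omega$ is a signed sum of $2^\omega$ indicator functions of subgroups.

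For nontrivial characters $\chi$ of $G$, Weil's bound gives $\sum_{c\in\overline C(\mathbb F_q)}\chi(\iota c)=O(\sqrt q)$ uniformly. So the number of $c\in C(\mathbb F_q)$ with $\iota(c)\in\Omega$ is
$$q|\Omega|/|G|+O(2^\omega\sqrt q),$$
which is positive for large $N$. ∎

## 4. Rational multisections have infinite rank

Call an elliptic fibration *admissible* if it is non-isotrivial or has a reduced singular fibre. In this section and the next, $X$ is a K3 surface with an admissible fibration $\pi$ and a second elliptic fibration $\pi'$. Their fibre classes satisfy $f\cdot f'>0$. Objects attached to $\pi'$ carry a prime.

**Proposition 6.** *There are a rational curve $R\subset X$ and an integer $a_0\ge1$ such that the curves $Z_a=\mu'_a(R)$, for $a\in a_0\mathbb Z$, are multisections of $\pi$ with the following property. If $Q_a\in X_\eta(\overline K)$ lies over the generic point of $Z_a$, then the points $\delta(Q_a)$ span an infinite-dimensional subspace of $J(\overline K)\otimes\mathbb Q$.*

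*Proof.* **Step 1: the choice of $R$.** We show that only finitely many rational multisections $R$ of $\pi'$ have $\delta'(R)$ torsion. Since $\delta'$ is finite, it suffices to bound the order of a torsion point of $J'$ over a rational function field $k(R)\supset K'$. If $J'$ is non-isotrivial, this is Levin's uniform bound [Le].

Otherwise $J'$ is a twist of a constant curve $F'$, split by a Galois cover $C_0\to\mathbb P^1$ whose group embeds in $\operatorname{Aut}F'$. All but finitely many points of $F'(k)$ have trivial stabilizer, so their field of definition on $J'$ is $k(C_0)$. The surface $F'\times C_0$ separably dominates a K3 surface, so it has a nonzero regular 2-form. Hence $C_0$ is not rational, and $k(C_0)\not\subset k(R)$. This gives the bound.

By [Ta, Thm. 1.1], $X$ contains infinitely many rational curves. We can therefore choose a rational multisection $R$ of both fibrations with $\delta'(R)$ of infinite order.

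**Step 2: degrees.** Let $\nu\colon\mathbb P^1\to R$ be the normalization and put $\nu_a=\mu'_a\nu$. Choose $t\in\mathbb P^1(k)$ with $\nu(t)\in X^{\pi'}$, and let $e$ be the ramification index of $\pi\nu$ at $t$. The restriction of $\delta'\nu$ to $\operatorname{Spec}\mathcal O_{\mathbb P^1,t}/\mathfrak m_t^{e+1}$ is defined over a finite ring, so it has a finite order $a_0$.

For $a\in a_0\mathbb Z$, the maps $\nu_a$ and $\nu$ agree on this subscheme. So $\pi\nu_a$ is nonconstant, with inseparable degree at most $e$.

The $\nu_a$ are distinct and defined over one finite field, and $\pi'\nu_a=\pi'\nu$. Also $\pi$ is finite on the generic fibre of $\pi'$. Hence only finitely many $a$ give $\pi\nu_a$ any given degree. The degree of $\nu_a$ onto its image divides $\deg\pi'\nu$. We conclude that $Z_a\cdot f'$ is bounded, that $Z_a\to B$ has inseparable degree at most $e$, and that its separable degree tends to infinity with $|a|$.

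**Step 3.** Suppose that the span is finite-dimensional. Choose a finite extension $L/K$ such that every $\delta(Q_a)$ has a positive multiple in $J(L)$. Enlarge $L$ so that $X_\eta\otimes L\cong J_L$ and $J_L$ is semistable, and so that $J_L$ is constant if $\pi$ is isotrivial.

Let $\Sigma_a$ be the set of conjugates of $Q_a$ over $L$. Its elements differ by torsion points, and $n_a=|\Sigma_a|\to\infty$. Regard $\pi'$ as a rational function $u$ on $X$. By Step 2, the nonconstant function $u(Q_a)\in L(Q_a)$ has bounded degree. We contradict this.

*Non-isotrivial case.* We use the Fourier argument of Hindry and Silverman [HS]. Extend each place $v$ of $L$ to $\overline K$. At a multiplicative place, with Tate parameter $q_v$, the valuation divided by $v(q_v)$ defines a homomorphism $r_v\colon J(\overline K)\to\mathbb R/\mathbb Z$.

The Néron local heights satisfy $\lambda_v\ge0$ at good places and $\lambda_v(P)\ge\frac12v(q_v)\mathbf B_2(r_v(P))$ at multiplicative places [Si, VI.4]. Here $\mathbf B_2$ is the periodic second Bernoulli function. Summing over the nonzero differences of points of $\Sigma_a$, all of height zero, gives
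$$\sum_{v\ \mathrm{mult.}}v(q_v)\sum_{P,P'\in\Sigma_a}\mathbf B_2\big(r_v(P)-r_v(P')\big)\le\frac{n_a}6\sum_{v\ \mathrm{mult.}}v(q_v).$$
The function $\mathbf B_2$ has mean zero, and its other Fourier coefficients are positive. So each nontrivial Weyl sum of $(r_v(P))_{P\in\Sigma_a}$ is $O(\sqrt{n_a})$, and these points equidistribute in $\mathbb R/\mathbb Z$.

Fix a multiplicative place $v$, and view $u$ as a function of the Tate coordinate $\xi$. On a closed annulus of positive width without zeros or poles of $u$, we have $u=b\xi^j(1+h)$ with $v(h)$ bounded below by a positive constant. After shrinking the annulus, one of the functions $u$, $1/u$, or $u-b_0$ with $b_0\in k$ has valuation at least some $\varepsilon>0$ on it. Call this function $w$.

A positive proportion of $\Sigma_a$ lies in the annulus. Counting zeros above $v$, we obtain
$$\deg u(Q_a)=\deg w(Q_a)\ge\sum_{P\in\Sigma_a}\max\{0,v(w(P))\}\longrightarrow\infty.$$

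*Isotrivial case.* Write $J_L=F_L$ and $L=k(C)$, with $C$ smooth and complete. The surface $Y=F\times C$ is birational to $X\times_BC$.

The map $u\colon Y\dashrightarrow\mathbb P^1$ is not a morphism. To see this, take a component $\Theta$ of a reduced singular fibre of $\pi$ with $\Theta\cdot f'>0$. Since $\pi$ is smooth at its generic point, $\Theta$ gives a divisorial valuation of $k(Y)$ with residue field $k(\Theta)$, in which $u$ has nonconstant residue. Its centre on $Y$ lies in a fibre $F\times\{c\}$. As $\Theta$ is rational, the centre is a point, and $u$ is undefined there.

Let $D$ be the moving part of the pencil defined by $u$. Let $m_i$ be its multiplicities at the base points, including infinitely near ones. Then $D^2=\sum m_i^2>0$.

Let $Z\subset Y$ be the curve defined by $Q_a$, and let $\Phi$ be any fibre $F\times\{c\}$. The conjugates of $Q_a$ differ from it by distinct constants in $F(k)$. So $Z$ meets $\Phi$ in $n_a$ distinct points, each with intersection multiplicity equal to the inseparable degree of $Z\to C$. All multiplicities of $Z$ are therefore at most $e$, and
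$$\deg u(Q_a)\ge D\cdot Z-e\sum m_i.$$

The class $D-\frac{D^2}{2D\cdot\Phi}\Phi$ is isotropic and positive on $\Phi$. Also $Z^2\ge0$, because $Z$ moves under translation by $F$. The Hodge index theorem gives $D\cdot Z\ge\frac{D^2}{2D\cdot\Phi}\,n_a$. So again $\deg u(Q_a)\to\infty$. ∎

## 5. Surfaces with two fibrations

**Proposition 7.** *In the situation of §4, the fibration $\pi'$ has (P).*

*Proof.* Let $x_1,\dots,x_m\in X^{\pi'}(k)$, and take $S$ from Lemma 3(a) for $\pi'$. Let $E_j$ be the $\pi'$-fibre through $x_j$, with origin $x_j$. It suffices to find a rational curve meeting each $E_j$ in a point of order prime to $S$. Each $E_j$ is a multisection of $\pi$. Choose $P_j\in X_\eta(\overline K)$ over its generic point, and write $g_j$ for the same point viewed in $E_j(\overline K)$.

If $\pi$ is non-isotrivial, put $\mathcal O=\mathbb Z$ and $r=40m+1$.

If $\pi$ is isotrivial, put $r=1$ and identify $J_{\overline K}$ with a constant curve $F$. Then $\operatorname{End}_KJ$ is the centralizer in $\operatorname{End}F$ of a cyclic group of automorphisms. It contains an imaginary quadratic order $\mathcal O$. Indeed, if this group has order greater than 2, it generates one. Otherwise the centralizer is $\operatorname{End}F$, which contains one because $k=\overline{\mathbb F}_p$.

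Let $W\subset J(\overline K)\otimes\mathbb Q$ be the $\mathcal O\otimes\mathbb Q$-span of the $\delta(P_j)$ and, in the isotrivial case, of all $\psi(g_j)$ with $\psi\in\operatorname{Hom}(E_j,F)$. It is finite-dimensional. Proposition 6 provides rational multisections $Z_1,\dots,Z_r$ with points $Q_i$ such that the $\delta(Q_i)$ are independent modulo $W$.

Choose a smooth curve $C$, lying over the smooth locus of $\pi$, over which all $P_j$ and $Q_i$ are sections. In the isotrivial case we also require that $J$ become $F$ over $C$.

For $j=0,\dots,m$ we construct an index set $I$, elements $a_i\in\mathcal O$ for $i\in I$, and points $c_1,\dots,c_j\in C(k)$ such that
$$\mu_{a_i}(Q_i(c_h))=P_h(c_h),\qquad g_h(c_h)\text{ has order prime to }S\qquad(i\in I,\ h\le j).$$
Start with $I=\{1,\dots,r\}$ and $a_i=0$. To pass from $j-1$ to $j$, choose $M\ge1$ killing all $\delta(Q_i(c_h))$ with $h<j$. For $i\in I$ put
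$$U_i=P_j-\mu_{a_i}(Q_i),\qquad V_i=M\delta(Q_i).$$
We have $dU_i=\delta(P_j)-(1+da_i)\delta(Q_i)$, and $1+da_i\ne0$ since $d\ge2$. So each of the families $(U_i)$ and $(V_i)$ is independent modulo $W$.

In the non-isotrivial case, apply Proposition 4 with $g=g_j$. In the isotrivial case, apply Proposition 5. Its hypothesis holds, since otherwise $nU_1-\psi(g_j)$ would be constant, hence torsion, for some $n\ge1$ and some $\psi$. That would give $U_1\in W$.

We obtain a point $c_j$ with $g_j(c_j)$ of order prime to $S$ and $U_i(c_j)=b_iV_i(c_j)$, where $b_i\in\mathcal O$. To achieve this we remove at most 40 indices from $I$ in the non-isotrivial case, and none in the isotrivial case. Replace $a_i$ by $a_i+Mb_i$. This gives the required equality at $c_j$ and preserves the earlier ones.

After $m$ steps some index $i$ remains. The rational curve $\mu_{a_i}(Z_i)$ contains all the points $P_j(c_j)$. ∎

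## 6. Reduction to two fibrations

**Lemma 8.** *Every elliptic K3 surface over $k$ has an admissible elliptic fibration.*

*Proof.* Suppose $X$ has a fibration that is not admissible. Its singular fibres have types $I_0^*,IV^*,III^*,II^*$, with Euler numbers $6,8,9,10$. So there are three or four of them. Their root lattices $D_4,E_6,E_7,E_8$ give a sublattice of $\mathrm{NS}(X)$ of rank at least 16 and discriminant prime to $p$.

Thus $\rho\ge18$, and the $p$-part of the discriminant group of $\mathrm{NS}(X)$ needs at most $\rho-16$ generators. For $\ell\ne p$, the $\ell$-part needs at most $22-\rho$, since $\mathrm{NS}(X)\otimes\mathbb Z_\ell$ is primitive in the unimodular lattice $H^2(X,\mathbb Z_\ell(1))$. An even indefinite lattice of rank $\rho$ whose discriminant group needs at most $\rho-3$ generators splits off a hyperbolic plane [Ni, Cor. 1.13.5]. So $X$ has an elliptic fibration with a section.

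If this fibration is also not admissible, take two of its singular fibres. Each has a central component meeting at least three others. Join the two central components by the chain of $(-2)$-curves through the section, and add two further neighbours of each. This configuration supports a fibre of type $I_n^*$, $n\ge4$, of another elliptic fibration. Its $j$-invariant has a pole, so it is admissible. ∎

**Lemma 9.** *For every elliptic K3 surface $(X,\pi)$ there is an elliptic K3 surface $(X_1,\pi_1)$ with the same Jacobian, with a surjective $B$-morphism $X_1^{\pi_1}\to X^\pi$, and with a second elliptic fibration.*

*Proof.* If $\rho=22$, then $X$ has an automorphism whose characteristic polynomial on $\mathrm{NS}(X)$ is irreducible of degree 22 [Br]. It moves the fibre class, so we take $X_1=X$.

Let $\rho<22$. We recall the following from [Hu, Ch. 11, §§4–5] and [Ta, §§2–3]. The elliptic K3 surfaces with the given Jacobian form its Tate–Shafarevich group. This is a torsion group with elements of every prime order $\ell\ne p$. The order of a class $[Y]$ divides the fibre degree of every divisor on $Y$. The class $j[Y]$ is represented by the degree $j$ Jacobian $Y_j$, and for $j\geq1$ the natural map $Y\dashrightarrow Y_j$ is a surjective morphism on the unions of smooth fibres.

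Choose a prime $\ell\ge7$, different from $p$, that does not divide the order of $[X]$. Let $[Y]$ be the sum of $[X]$ and a class of order $\ell$. Then $[X]$ is a multiple of $[Y]$. The fibre class $f$ in $N=\mathrm{NS}(Y)$ satisfies $f\cdot N\subset\ell\mathbb Z$. If $Y$ has two fibrations we are done, so assume it has only one. We use the following observation.

$(*)$ *Suppose a K3 surface has only one elliptic fibration, and $e$ is a primitive isotropic class with $e\cdot\mathrm{NS}\subset\ell\mathbb Z$. Then every primitive isotropic class is congruent to $\pm e$ modulo $\ell$.*

Indeed, all such classes are related by signs and $(-2)$-reflections, and these reflections fix $e$ modulo $\ell$.

Let $h\in N$ be ample, and let $g$ be the primitive class on the ray of $2(h\cdot f)h-h^2f$. Then $g^2=0$ and $n=g\cdot f>0$. By $(*)$ we have $g\equiv\epsilon f\pmod\ell$ with $\epsilon=\pm1$. Choose $j>0$ prime to $n(h\cdot f)$ with $j\equiv2\pmod\ell$. Then $[Y]$, and hence $[X]$, is a multiple of $[Y_j]$.

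The surface $Y_j$ is the fine moduli space of $h$-stable sheaves on $Y$ with Mukai vector $v=(0,f,j)$. Therefore $\mathrm{NS}(Y_j)\cong v^\perp/\mathbb Zv$ ([Hu, Ch. 11, §4], [LO]). Here $v^\perp$ is taken in $\mathbb Z\oplus N\oplus\mathbb Z$ with the pairing
$$\langle(r,c,s),(r',c',s')\rangle=c\cdot c'-rs'-r's.$$

The vectors $e=(0,0,1)$ and $w=(n,jg,0)$ are isotropic and lie in $v^\perp$. They are primitive modulo $v$, because $f$ and $g$ are primitive and $\gcd(n,j)=1$. Any $(r,c,s)\in v^\perp$ has $rj=c\cdot f$, so its pairing $-r$ with $e$ is divisible by $\ell$. Finally,
$$w\equiv(0,\epsilon jf,0)\equiv\epsilon jv-4\epsilon e\pmod\ell.$$
Since $4\not\equiv\pm1\pmod\ell$, observation $(*)$ shows that $Y_j$ has more than one elliptic fibration. Take $X_1=Y_j$. ∎

**Proof of Theorem 1.** By Lemma 8, $X$ has an admissible fibration $\pi_0$. Apply Lemma 9 to it. The resulting fibration $\pi_1$ on $X_1$ has the same Jacobian, so it is admissible. The second fibration on $X_1$ has (P) by Proposition 7, and then $\pi_1$ has (P) by Lemma 3(b).

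Lifting points and pushing curves forward along $X_1^{\pi_1}\to X^{\pi_0}$ shows that $\pi_0$ has (P). By Lemma 3(b), so does $\pi$.

Every curve constructed is the image of the single curve $R$ of Proposition 6 under a composite of the map $X_1\dashrightarrow X$ and maps $\mu_a$. These belong to finitely many fixed fibrations, with $a$ in $\mathbb Z$ or in the fixed order $\mathcal O$. All of them are defined over one finite field. ∎

## References

- [BLV] A. Bandini, I. Longhi, S. Vigni, Torsion points on elliptic curves over function fields and a theorem of Igusa, *Expo. Math.* 27 (2009).
- [BM] A. Baragar, D. McKinnon, K3 surfaces, rational curves, and rational points, arXiv:0709.0663.
- [Br] S. Brandhorst, Automorphisms of Salem degree 22 on supersingular K3 surfaces of higher Artin invariant, *Math. Res. Lett.* 25 (2018).
- [BT00] F. Bogomolov, Yu. Tschinkel, Density of rational points on elliptic K3 surfaces, *Asian J. Math.* 4 (2000).
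- [BT05] F. Bogomolov, Yu. Tschinkel, Rational curves and points on K3 surfaces, *Amer. J. Math.* 127 (2005).
- [Gh] D. Ghioca, Elliptic curves over the perfect closure of a function field, *Canad. Math. Bull.* 53 (2010).
- [GM] R. Gupta, M. R. Murty, Primitive points on elliptic curves, *Compositio Math.* 58 (1986).
- [Go] T. Gong, On potential density of rational points on hyperkähler varieties, arXiv:2611.00311.
- [HS] M. Hindry, J. Silverman, On Lehmer's conjecture for elliptic curves, *Séminaire de Théorie des Nombres, Paris 1988–1989*.
- [Hu] D. Huybrechts, *Lectures on K3 Surfaces*, Cambridge University Press, 2016.
- [HV] C. Hall, J. F. Voloch, Towards Lang–Trotter for elliptic curves over function fields, *Pure Appl. Math. Q.* 2 (2006).
- [Le] M. Levin, On the group of rational points on elliptic curves over function fields, *Amer. J. Math.* 90 (1968).
- [LO] M. Lieblich, M. Olsson, Fourier–Mukai partners of K3 surfaces in positive characteristic, *Ann. Sci. Éc. Norm. Supér.* 48 (2015).
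- [Ni] V. Nikulin, Integral symmetric bilinear forms and some of their applications, *Math. USSR Izv.* 14 (1980).
- [Pi] R. Pink, On the order of the reduction of a point on an abelian variety, *Math. Ann.* 330 (2004).
- [Si] J. Silverman, *Advanced Topics in the Arithmetic of Elliptic Curves*, Springer, 1994.
- [Ta] S. Tayou, Rational curves on elliptic K3 surfaces, *Math. Res. Lett.* 27 (2020).
- [vL] R. van Luijk, An elliptic K3 surface associated to Heron triangles, *J. Number Theory* 123 (2007).
- [Vo] J. F. Voloch, Primitive points on constant elliptic curves over function fields, *Bol. Soc. Brasil. Mat.* 21 (1990).
- [Zo] H. Zou, Rational multisections and unirationality of supersingular K3 surfaces, arXiv:2611.26115.
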